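\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{{\rm SL}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Don}{\mathsf D}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\str}{str}

\begin{document}
\title{$SU(n)$ representations of knot groups with prescribed holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
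Given a nontrivial knot in $S^3$ and a matrix $A\in SU(n)$, we prove that some $SU(n)$ representation of the knot group sends the longitude to $A$. We deduce that, in every rank, the knot group has a smooth $(n-1)$--dimensional family of characters of irreducible non-metabelian $SU(n)$ representations, almost all with dense image. No assumption on the Alexander polynomial or on twisted cohomology is needed.

This follows from a theorem about links in arbitrary closed oriented 3-manifolds. The meridians can be sent to arbitrary conjugacy classes, in every compact connected semisimple Lie group, if and only if each component has algebraic intersection number zero with each embedded 2-sphere.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $K$ denotes an oriented knot in an integral homology 3-sphere $\Sigma$, with exterior $N_K$, meridian $\mu$ and longitude $\la$. In \cite{BF12}, Boden and Friedl obtain $(n-1)$--dimensional families of irreducible $SU(n)$ and $\SL(n,\CC)$ representations of $\pi_1(N_K)$ by deforming an irreducible metabelian representation $\al$. They need a nontrivial Alexander polynomial, so that $\al$ exists, and they need $\dim H^1(N_K;sl(n,\CC)_{{\rm ad}\,\al})=n-1$. Other constructions of large families in $\SL(n,\CC)$ require a suitable root of the Alexander polynomial \cite{BH15}, a hyperbolic structure \cite{MP12}, or a rank that is large compared with $K$ \cite{FH16}.

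In rank two, Kronheimer and Mrowka showed that every nontrivial knot in $S^3$ has irreducible $SU(2)$ representations \cite{KM04a,KM04b}. Symmetric powers of these have higher rank, but their images lie in a 3-dimensional subgroup. In this paper, we construct $(n-1)$--dimensional families of unitary representations for all such knots and all $n$, and we show that the holonomy of the longitude can be chosen freely.

To state the results, let $X_n(N_K)$ be the $\SL(n,\CC)$ character variety and let $T_n\subset SU(n)$ be the diagonal subgroup.

\begin{thm}\label{thm1}
Suppose that $0$--surgery on $K$ has no $S^1\times S^2$ summand, and let $n\geq2$. Then for every $A\in SU(n)$ there is a representation $\al\colon\pi_1(N_K)\to SU(n)$ with $\al(\la)=A$. Moreover:
\begin{enumerate}
\item[(i)] There are an open ball $B\subset T_n$ and a real analytic family $\al_t$, $t\in B$, of irreducible non-metabelian $SU(n)$ representations with $\al_t(\la)=t$. Their characters form a smooth family of real dimension $n-1$. For almost every $t$, the image of $\al_t$ is dense in $SU(n)$.
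\item[(ii)] On some algebraic component of $X_n(N_K)$, the characteristic polynomial of the longitude defines a dominant map to $\CC^{n-1}$. The general character on this component is irreducible.
\end{enumerate}
\end{thm}

By Gabai \cite{Ga87}, the hypothesis holds for every nontrivial knot in $S^3$. It is also necessary: if the $0$--surgery contains a non-separating sphere, then $\al(\la)=e^{2\pi i/n}I$ is impossible.

For $n=2$ and $\Sigma=S^3$, the first assertion can be extracted from the holonomy perturbation arguments of \cite{KM04b,Ze18}. In higher rank, the value $A=e^{2\pi i/n}I$ was obtained for fibered knots by Frohman \cite{Fr93}, and for $n=3$ it follows from work of Daemi, Iida and Scaduto \cite{DIS24}. Holonomy perturbations do not reach a general $A$ when $n\geq3$, because the meridian can have a repeated eigenvalue without being central.

The longitude is the meridian of the dual knot in the $0$--surgery. Our second result determines exactly when the meridians of a link can be prescribed.

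\begin{thm}\label{thm2}
Let $L=L_1\cup\dots\cup L_m$ be an oriented link in a closed connected oriented 3-manifold $Y$, with meridians $\mu_1,\dots,\mu_m$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every compact connected semisimple Lie group $G$ and all $g_1,\dots,g_m\in G$, there is a homomorphism $\al\colon\pi_1(Y\sm L)\to G$ such that $\al(\mu_i)$ is conjugate to $g_i$ for each $i$.
\item[(ii)] $L_i\cdot S=0$ for each $i$ and each embedded 2-sphere $S\subset Y$.
\end{enumerate}
\end{thm}

For central $g_i$, this is a statement about flat projective bundles, proved for $SU(2)$ in \cite{KM04a,KM10} and for $SU(3)$ in \cite{DIS24}.

The proof uses instantons of rank $n$ that are singular along a surface in a 4-manifold. The main step is Proposition \ref{prop-compare}. It says that, for a dense set of holonomies around the surface, a suitable singular Donaldson invariant is a nonzero multiple of the ordinary one. The multiple is a characteristic number of a space of flags in a general stable bundle on the surface. This idea goes back to Kronheimer and Mrowka, who related singular $SU(2)$ invariants to maximal line subbundles in \cite{KM95}. Our argument needs no Floer homology for singular connections, which is why the holonomy need not satisfy the monotonicity condition of \cite{KM11}.

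We then embed the punctured manifold $Y$ in a 4-manifold with nonzero invariants, adapting the proof of Property P \cite{KM04a}, and stretch a neck. This requires a non-vanishing result for Lefschetz fibrations. It is due to Kronheimer--Mrowka and Sivek \cite{Si15} for $n=2$, and to \cite{DIS24} for $n=3$. We did not find it in the literature for larger $n$, so we give a proof in Appendix \ref{app}. In Subsection \ref{sec-examples}, we give applications to Dehn surgery and to word maps.

\begin{remark}
The analytic foundations of higher rank gauge theory are quoted rather than reproved, and we list what we use in Section \ref{sec-floer} and Subsection \ref{sec-sing}. We do not claim that the family in Theorem \ref{thm1} contains a metabelian character, or that it consists of smooth points of the whole character variety.
\end{remark}

\section{Instanton homology}\label{sec-floer}

In this section, we recall the formal properties of $U(n)$ instanton homology from \cite{Kr05,KM11,DX20,DIS24}, and we explain how to count instantons on a K\"ahler surface. We fix $n\geq2$. All manifolds are oriented, and we identify cycles with their Poincar\'e duals.

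\subsection{Gluing}
A closed 3-manifold $Y$ with a 1-cycle $\ga$ is \emph{admissible} if each component of $Y$ contains a closed surface whose intersection number with $\ga$ is prime to $n$. Its instanton homology $I(Y,\ga)$ is a finite dimensional complex vector space with a relative $\ZZ/4n$ grading. Disjoint unions give tensor products, and reversing the orientation gives the dual space.

An \emph{insertion} on a 4-manifold $W$ is a polynomial $z$ in the classes $\mu_r(a)$, where $2\leq r\leq n$ and $a\in H_i(W)$ with $i\leq2$. The degree of $\mu_r(a)$ is $2r-i$. A cobordism $W$ between admissible pairs, with a relative 2-cycle $w$ and an insertion $z$, induces a linear map. This map depends on $w$ only through its homology class rel boundary. If the incoming boundary is empty, we call the resulting vector the \emph{relative invariant} of $W$.

The gluing theorem says that these maps compose, also along disconnected 3-manifolds, up to a nonzero factor that is independent of $z$. For a closed manifold $X$ with $b^+(X)>1$, the composite is the Donaldson invariant $\Don_{X,w}(z)$. We write $\doteq$ for equality up to such a factor.

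The product cobordism gives graded commuting operators $\mu_r(a)$ on $I(Y,\ga)$. With the cycle $[0,1]\times\ga+\sigma$, where $\sigma\in H_2(Y;\ZZ)$, it gives an invertible operator $\ep(\sigma)$ commuting with them. A special case of gluing is the supertrace formula
\begin{equation}\label{eq-trace}
\Don_{S^1\times Y,\,S^1\times\ga+\sigma}(z)\doteq\str\big(\ep(\sigma)z\mid I(Y,\ga)\big).
\end{equation}

\subsection{The product of a circle and a surface}
Let $F$ be a closed connected surface of genus $g\geq1$, and set $V=I(S^1\times F,S^1\times{\rm pt})$. Given a complex structure on $F$, let $M(F)$ be the moduli space of stable bundles of rank $n$ and degree $1$ with fixed determinant. It is a smooth projective variety of dimension $N=(n^2-1)(g-1)$. Put $a_r=\mu_r(F)$, $b_r=\mu_r({\rm pt})$ and $\ep=\ep(F)$.

\begin{prop}[{\cite[\S3]{DX20}, \cite[\S2]{DIS24}}]\label{prop-V}
The space $V$ is a graded commutative algebra with a nondegenerate invariant pairing $\langle\,,\rangle$. The product is induced by a pair of pants times $F$, the unit $1$ by $D^2\times F$, and the pairing by gluing along $S^1\times F$. The algebra is generated by $\ep$, the $a_r$, the $b_r$, and the odd classes $\mu_r(c)$ for $c\in H_1(F)$. The element $\ep$ has degree $-4$ and satisfies $\ep^n=1$. If $V$ is filtered by the degree of insertions, with $\ep$ in filtration zero, then the associated graded algebra is $H^*(M(F))\otimes\CC[\ep]/(\ep^n-1)$.
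\end{prop}

We use three consequences. First, $V$ is spanned by the elements
\begin{equation}\label{eq-span}
\ep^jz\quad(\deg z<2N)\qquad\text{and}\qquad\ep^ja_2^N,\qquad 0\leq j<n.
\end{equation}
Second, if $g=1$, then every homogeneous element of $V$ is a multiple of some $\ep^j$. Third, if $F\subset Y$ and $\ga\cdot F=1$, then $I(Y,\ga)$ is a $V$--module on which the generators act by the operators of the same name. To see this, cut out a tubular neighborhood of $F$ in $[0,1]\times Y$.

\subsection{Counting on K\"ahler surfaces}
Let $X$ be a compact K\"ahler surface, possibly an orbifold. Let $F$ be a smooth complex curve of genus at least two in its smooth locus, with $w\cdot F=1$. A connection determines a holomorphic bundle on $F$. For a divisor $H\subset M(F)$ in a sufficiently divisible ample class, let $Z(F,H)$ be the set of connections whose restriction to $F$ is unstable or lies in $H$.

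This closed set is the zero set of a continuous section of a line bundle whose first Chern class is a nonzero multiple of $\mu_2(F)$. Indeed, $H^2(M(F);\ZZ)\cong\ZZ$ and $\mu_2(F)$ is nonzero on $M(F)$. So over the open set of connections that are stable on $F$, such a line bundle can be identified with the pullback of $\mathcal O(H)$. We multiply the defining section of $H$ by a positive function that decays fast enough at the frontier of this open set, and extend by zero.

\begin{lem}\label{lem-count}
Let $F_1,\dots,F_d$ be homologous curves as above, with disjoint neighborhoods $\nu_i$, and put $Z_i=Z(F_i,H_i)$. Let $\mathcal M$ be a moduli space of unperturbed instantons for the K\"ahler metric, with no reducibles in its Uhlenbeck compactification. Suppose that:
\begin{enumerate}
\item[(i)] no ideal connection in a lower stratum lies in all those $Z_i$ for which $\nu_i$ contains no bubble point;
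\item[(ii)] $P=\mathcal M\cap Z_1\cap\dots\cap Z_d$ consists of regular points that are stable on each $F_i$, and the intersection is transverse.
\end{enumerate}
Then $P$ is a compact complex manifold. If $u$ is a class of degree $\dim_{\mathbb R}P$ on the space of irreducible connections, then the count of $\mu_2(F_1)^du$ for a small generic perturbation is a nonzero multiple of $\int_Pu$.
\end{lem}

\begin{proof}
Let the perturbations of the metric, the equations and the sections tend to zero. A sequence of solutions in the cut-down moduli spaces has an Uhlenbeck limit, with $L^p_1$ convergence away from the bubble points \cite{Kr05}. We may take our sections to be continuous in this topology. By (i) there are no bubbles, so the limit lies in $P$. By (ii) and the implicit function theorem, the perturbed cut-down space is isotopic to $P$. Its orientation is the complex one, up to an overall sign.
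\end{proof}

\section{Singular instantons and parabolic bundles}

In this section, we compute the relative invariant of $D^2\times F$ for connections that are singular along $0\times F$.

\subsection{Singular invariants}\label{sec-sing}
A \emph{weight} is a tuple $x$ of rational numbers $x_1>\dots>x_n$ with sum zero and $x_1-x_n<1$. Let $C_x$ be the conjugacy class of ${\rm diag}(e^{-2\pi ix_1},\dots,e^{-2\pi ix_n})$. The union of these classes is dense in $SU(n)$.

Let $D\subset X$ be a closed connected surface with trivial normal bundle. Let $E$ be a $U(n)$ bundle with $c_1(E)=w$, split along $D$ into line bundles $\ell_1,\dots,\ell_n$. We call the tuple $\mathbf d=(d_1,\dots,d_n)$ of their degrees the \emph{type}. We consider connections on $X\sm D$ with fixed determinant whose limiting holonomy around $D$ acts on $\ell_j$ by $e^{-2\pi ix_j}$. These are orbifold connections for a metric with cone angle $2\pi/\nu$ along $D$, where $\nu$ is a large common denominator of the $x_j$. Their index theory, orientations and compactness are developed in \cite[\S2]{KM11}. We need the following facts from there about Uhlenbeck limits.
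\begin{enumerate}
\item[(B1)] The number $c_2(E)$ does not increase, and it decreases if there is a bubble off $D$.
\item[(B2)] The expected dimension drops by at least $4$ for each bubble on $D$, and by at least $4n$ for each bubble off $D$.
\end{enumerate}

For $p\in D$, the line $\bigotimes_{i<j}\Hom(\ell_i,\ell_j)_p$ defines a line bundle on the space of irreducible connections. Let $\delta$ be its first Chern class. For an insertion $z$ supported away from $D$, the invariant $\Don^{x,\mathbf d}_{X,w}(\delta^rz)$ is defined as in the nonsingular case, with the factors $\delta$ represented near $r$ distinct points of $D$. The usual dimension count excludes bubbling in cut-down spaces of dimension at most one, because a bubble on $D$ costs four dimensions and releases at most one constraint, of codimension two. Since $\mathbf d$ is fixed, the dimension determines the energy, so no monotonicity is required.

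Suppose that $b^+(X)>1$ and that $w$ has degree one on some surface disjoint from $D$. Then reducibles are avoided in generic paths, and the invariant is independent of the metric. The gluing theorem holds along admissible 3-manifolds disjoint from $D$, since the analysis on the neck is unchanged. All of this applies equally to several disjoint surfaces, each with its own weight and type.

\subsection{Flags in stable bundles}
Let $F$ be a curve of genus $g\geq2$. A full flag of subbundles $E_1\subset\dots\subset E_n=E$ has type $\mathbf d$ if $\deg(E_j/E_{j-1})=d_j$. Put
$$r(\mathbf d)=\sum_{i<j}(d_j-d_i+1-g).$$
Let $\mathcal F(\mathbf d)$ be the space of pairs consisting of a bundle in $M(F)$ and a flag of type $\mathbf d$. We define $\delta$ on it using $\ell_j=E_j/E_{j-1}$.

\begin{lem}\label{lem-flags}
There are a type $\mathbf d$, with $r=r(\mathbf d)\geq0$, and a dense Zariski open set $U\subset M(F)$ such that the following hold for $E\in U$.
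\begin{enumerate}
\item[(i)] $E$ has no flag of a type $\mathbf d'$ with $r(\mathbf d')<r$.
\item[(ii)] $E$ is a regular value of $\mathcal F(\mathbf d)\to M(F)$. The fiber $\Fl(E)$ is nonempty and projective, of dimension $r$.
\item[(iii)] $\int_{\Fl(E)}\delta^r>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Deformations of flagged bundles on a curve are unobstructed. So by Riemann--Roch, $\mathcal F(\mathbf d)$ is empty or smooth of dimension $N+r(\mathbf d)$. We have $r(\mathbf d)={\rm const}-2\sum_{j<n}\deg E_j$, and stability bounds each $\deg E_j$ from above. Thus only finitely many types with $r(\mathbf d)$ below a given bound occur.

Every bundle has a flag, so some $\mathcal F(\mathbf d)$ dominates $M(F)$. Choose such a type with $r$ minimal. Then $r\geq0$, and (i) holds on a dense open set. After shrinking this set, every point of it is a regular value with nonempty fiber. A flag of subsheaves that is a limit of flags of type $\mathbf d$ must consist of subbundles, since otherwise its saturation would contradict (i). Hence $\Fl(E)$ is closed in a product of Quot schemes, which proves (ii).

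For each $p\in F$, the class $\delta$ is the pullback of the anticanonical class under the evaluation map from $\Fl(E)$ to the flag variety of the fiber $E_p$. Evaluation at sufficiently many points is injective. So $\delta$ is ample, which proves (iii).
\end{proof}

\subsection{Calculations}
Fix a weight $x$, and let $\mathbf d$ and $r$ be as in Lemma \ref{lem-flags}. Let $\Pi\in V$ be the relative invariant of $(D^2\times F,D^2\times{\rm pt})$ with a singularity of weight $x$ and type $\mathbf d$ along $0\times F$, and with insertion $\delta^r$.

\begin{prop}\label{prop-Pi}
We have $\Pi=c\cdot1$ for some $c\neq0$.
\end{prop}

\begin{proof}
We pair $\Pi$ with the elements (\ref{eq-span}). The number $\langle\Pi,\ep^jz\rangle$ counts singular instantons on $\PP^1\times F$ with $w=[\PP^1\times{\rm pt}]+j[F]$. Here the metric is a product, and $\PP^1$ has a cone point at $0$ and a long cylindrical neck. This metric is K\"ahler.

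The energy is bounded independently of the length of the neck. So if the neck is long, every solution, including those in lower strata, is close to a flat connection on some unit segment of the neck. Flat connections on $S^1\times F$ are irreducible and are stable on $F$. The same argument applies with a small perturbation on the neck. Hence we meet no reducibles when we turn that perturbation off, and we may compute with small perturbations of the K\"ahler equations.

By the Kobayashi--Hitchin correspondence for parabolic bundles \cite{Bi96}, the unperturbed solutions are the parabolically stable pairs consisting of a holomorphic bundle $E$ on $\PP^1\times F$ and a flag in $E|_{0\times F}$. Put $\De=c_2(\End E)$. The expected complex dimension is
$$\De+N+r(\mathbf d).$$
We have just seen that $E$ is stable on the general fiber ${\rm pt}\times F$. It is therefore slope stable for some polarization. By Bogomolov's inequality $\De\geq0$, and equality forces $E$ to be projectively flat. In that case $E$ is a twist of the pullback of a bundle in $M(F)$, so $n$ divides $j$ and $j=0$.

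If $\deg z<2N$, the relevant moduli space has $\De<0$. If $z=a_2^N$, it has $\De=0$. By (B1), lower strata have no larger value of $\De$. So the moduli space and all its lower strata are empty, and the pairing vanishes, except when $z=a_2^N$ and $j=0$.

In this last case, the pullback of any pair in $\mathcal F(\mathbf d)$ is parabolically stable once the area of $\PP^1$ is large. Indeed, a subsheaf of intermediate rank has slope at most $1/n-1/n^2$ on $F$, while its parabolic slope on $\PP^1$ is bounded above uniformly. Thus the moduli space is $\mathcal F(\mathbf d)$. It is regular, because the obstruction space is dual to a subspace of
$$H^0(F,\End_0E\otimes K_F)\otimes H^0(\PP^1,\mathcal O(-1))=0.$$

Choose divisors $H_1,\dots,H_N\subset M(F)$ that meet transversely in a nonempty finite subset $Q$ of $U$. Impose them on $N$ distinct fibers away from $0\times F$. The cut-down space is $\bigsqcup_{E\in Q}\Fl(E)$, and it is cut out transversely by Lemma \ref{lem-flags}(ii).

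An ideal connection in a lower stratum again has $\De=0$, so by (B1) all its bubbles lie on $0\times F$. If it satisfies the $N$ constraints, it comes from a bundle in $Q$ with a flag of some type $\mathbf d'$. By (B2) we have $r(\mathbf d')<r$, which contradicts Lemma \ref{lem-flags}(i). Lemma \ref{lem-count} now gives
$$\langle\Pi,a_2^N\rangle\doteq\sum_{E\in Q}\int_{\Fl(E)}\delta^r>0.$$

The same argument without the singularity shows that $1$ pairs to zero with every element of (\ref{eq-span}) other than $a_2^N$, and that $\langle1,a_2^N\rangle\neq0$. Hence $\Pi-c\cdot1$ is orthogonal to all of $V$ for some $c\neq0$. Since the pairing is nondegenerate, it is zero.
\end{proof}

\section{Main Results}

In \S\ref{sec-compare}, we compare singular and nonsingular invariants, and we use the comparison to produce representations. In \S\ref{sec-embed}, we build a 4-manifold to which this applies. The proofs of Theorems \ref{thm1} and \ref{thm2} are in \S\ref{sec-proof}, and \S\ref{sec-examples} contains examples.

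\subsection{Comparison arguments}\label{sec-compare}

\begin{prop}\label{prop-compare}
Let $X$ be a closed 4-manifold with $b^+(X)>1$, and let $w\in H^2(X;\ZZ)$. Let $D_1,\dots,D_m\subset X$ be disjoint connected surfaces of genus at least two, with $D_i\cdot D_i=0$ and $w\cdot D_i=1$. Assign a weight $x^i$ to each $D_i$. Then there are types $\mathbf d^i$ and integers $r_i\geq0$ such that
$$\Don^{x,\mathbf d}_{X,w}(\delta_1^{r_1}\cdots\delta_m^{r_m}z)\doteq\Don_{X,w}(z)$$
for all insertions $z$ supported away from the $D_i$.
\end{prop}

\begin{proof}
A parallel copy of $D_1$ is a surface of degree one disjoint from the singular locus, so the left side is independent of the metric. Represent $w$ by a cycle that meets a tubular neighborhood of each $D_i$ in one normal disk, and cut along the boundaries of these neighborhoods. Both sides are obtained by pairing the relative invariant of the exterior with a tensor product. The factors are the elements $\Pi$ on the left and the units on the right. Now apply Proposition \ref{prop-Pi}.
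\end{proof}

\begin{cor}\label{cor-flat}
In this situation, suppose that $\Don_{X,w}(z)\neq0$ for some such $z$. Let $Y'\subset X$ be a closed connected oriented hypersurface, transverse to the $D_i$, on which $w$ is divisible by $n$. Then $\pi_1(Y'\sm\bigcup D_i)$ has an $SU(n)$ representation that sends the meridians of $Y'\cap D_i$ into $C_{x^i}$ for each $i$.
\end{cor}

\begin{proof}
Choose orbifold metrics containing a product collar $[-t,t]\times Y'$. By Proposition \ref{prop-compare}, one fixed singular moduli space is nonempty for every $t$ and for arbitrarily small perturbations. By compactness, for every $t$ there is an unperturbed singular instanton, with energy bounded independently of $t$. As $t\to\infty$, we can choose unit segments of the collar on which the energy tends to zero. A subsequence converges to a projectively flat orbifold connection on $Y'$ with the same weights. Its determinant is the $n$-th power of a line bundle on $Y'$. Twisting by the inverse of that line bundle gives the required flat $SU(n)$ connection.
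\end{proof}

\subsection{Embedding arguments}\label{sec-embed}
The following result is proved in Appendix \ref{app}.

\begin{prop}\label{prop-Lef}
Let $X\to S^2$ be a Lefschetz fibration with $b^+(X)>1$, with fiber $F$ of genus at least two, and with non-separating vanishing cycles. If $w\cdot F=1$, then $\Don_{X,w+jF}(z)\neq0$ for some integer $j$ and some polynomial $z$ in the classes $\mu_r(F)$ and $\mu_r({\rm pt})$.
\end{prop}

We write $Y^\circ$ for $Y$ with an open ball removed, chosen disjoint from $L$.

\begin{prop}\label{prop-embed}
Suppose that $(Y,L)$ satisfies condition {\rm(ii)} of Theorem \ref{thm2}, with $m\geq1$. Then there are $X$, $w$, $D_1,\dots,D_m$ and $z$ as in Proposition \ref{prop-compare}, with $\Don_{X,w}(z)\neq0$, and an embedding $Y^\circ\times[0,1]\subset X$ such that $w$ is divisible by $n$ on $Y^\circ$ and
$$D_i\cap(Y^\circ\times[0,1])=L_i\times[0,1].$$
\end{prop}

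\begin{proof}
Write $Y$ as a connected sum of irreducible manifolds $Y_1,\dots,Y_s$ with $b_1>0$, a rational homology sphere $Z$, and copies of $S^1\times S^2$. Then $H^2(Y^\circ;\ZZ)$ is the direct sum of the groups $H^2$ of the summands. By hypothesis, $[L_i]$ has no component in the $S^1\times S^2$ summands.

\emph{Step 1: a symplectic manifold.}
Each $Y_l$ has a co-orientable taut foliation \cite{Ga83}. Hence $Y_l\times[-1,1]$ has a symplectic form that weakly fills a contact structure on its boundary. This is due to Eliashberg and Thurston \cite{ET98}, and to \cite{Bo16,KR17} for foliations of low regularity.

Let $W_0$ be the Stein domain obtained from the 4-ball by attaching handles along $m+1$ split copies of the link formed by a $0$--framed right-handed trefoil and its $(-2)$--framed meridian. It contains disjoint nuclei $N_0,\dots,N_m$. The group $H_2(N_i)$ has a basis $A_i,B_i$ with $A_i^2=B_i^2=0$ and $A_i\cdot B_i=1$, and $A_i$ is represented by an embedded torus. Let $T$ be the torus representing $A_0$.

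Join $W_0$ and the $Y_l\times[-1,1]$ by Weinstein 1-handles to get a connected weak filling $W$. By \cite{El04} and \cite[Theorem 8 and Lemma 12]{KM04a}, $W$ embeds in a closed symplectic manifold $(X_0,\om)$ such that $H^2(X_0;\ZZ)\to H^2(W;\ZZ)$ is onto. Blow up a point outside $W$, so that $X_0$ has a class of odd square supported outside $W$. The class $[\om]$ vanishes on the nuclei. We perturb and rescale $\om$, keeping this property, so that $[\om]$ is $2n$ times an integral class. We fix such an integral class.

Choose $\xi_i^0\in H^2(X_0;\ZZ)$ whose restriction to each $Y_l$ is the corresponding component of $[L_i]$. The nuclei are unimodular and disjoint from the $Y_l$, so we may take $\xi_i^0$ orthogonal to them. Adding the odd class if necessary, we may also assume that $(\xi_i^0)^2$ is even.

\emph{Step 2: a Lefschetz fibration.}
For suitable arbitrarily large $k$, there is a Lefschetz pencil on $X_0$ in the class $k[\om]$ whose fibers are all irreducible \cite{Do99,Sm01}. Move its base points outside $W$ by an isotopy and blow them up. We get a Lefschetz fibration $X_1$ with $b^+(X_1)>1$, exceptional spheres $E_a$, and fiber class $F=k[\om]-\sum_aE_a$. For large $k$, the fiber has genus at least two.

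The number of base points grows quadratically in $k$. So for large $k$ we can choose one exceptional sphere $E_0$, and disjoint sets $I_1,\dots,I_m$ of the others with $|I_i|=k\,|\om\cdot\xi_i^0|$. Choose the signs in
$$\eta_i=\xi_i^0\pm\sum_{a\in I_i}E_a$$
so that $F\cdot\eta_i=0$. Since $|I_i|$ is even, so is $\eta_i^2$. We can therefore choose integers $b_{ij}$, for $1\leq i,j\leq m$, with $b_{ij}+b_{ji}=-\eta_i\cdot\eta_j$. Put
$$\xi_i=\eta_i+A_i+\sum_{j=1}^mb_{ij}B_j,\qquad w_1=E_0+\sum_{j=0}^mB_j.$$
For all $i$ and $j$, these classes satisfy
\begin{equation}\label{eq-numbers}
\xi_i\cdot\xi_j=\xi_i\cdot F=\xi_i\cdot T=F\cdot T=0,\qquad w_1\cdot\xi_i=w_1\cdot F=w_1\cdot T=1.
\end{equation}
Apply Proposition \ref{prop-Lef}, and replace $w_1$ by $w_1+jF$. Then $\Don_{X_1,w_1}(z)\neq0$ for a polynomial $z$ in the $\mu_r(F)$ and $\mu_r({\rm pt})$. The equations (\ref{eq-numbers}) still hold, and $w_1$ is divisible by $n$ on each $Y_l$. By tubing along $T$, we represent $F$ and the $\xi_i$ by surfaces disjoint from $T$, and $w_1$ by a surface meeting $T$ once.

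\emph{Step 3: the summand $Z$.}
Let $X^+=S^1\times(T^3\#Z)$ and $w^+=S^1\times\ga$, where $\ga\subset T^3$ is a circle meeting a 2-torus $T'\subset T^3$ once. By \cite[\S8]{DIS24}, the framed instanton homology of $Z$ has Euler characteristic $|H_1(Z)|^{n-1}$. In particular, $I(T^3\#Z,\ga)$ has nonzero Euler characteristic, and (\ref{eq-trace}) gives $\Don_{X^+,w^+}(1)\neq0$.

Place $T'$ in one slice of $X^+$. The relative invariant of its exterior is then a nonzero homogeneous element of the algebra $V$ of a torus. So it is a nonzero multiple of a power of $\ep$. After adding a multiple of $T'$ to $w^+$, it is a nonzero multiple of $1$. Let $(X,w)$ be the fiber sum of $(X_1,w_1)$ and $(X^+,w^+)$ along $T$ and $T'$. Then $b^+(X)>1$, and gluing gives
$$\Don_{X,w}(z)\doteq\Don_{X_1,w_1}(z)\neq0.$$

The manifold $X$ contains disjoint copies of the punctured manifolds $Y_l^\circ$ and $Z^\circ$, the latter in a slice of $X^+$. A punctured $S^1\times S^2$ embeds in a 4-ball. Joining all of these along arcs gives an embedding of $Y^\circ$, which we thicken to $Y^\circ\times[0,1]$. The class $w$ is divisible by $n$ on $Y^\circ$.

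Choose disjoint curves $c_i\subset Z^\circ$ representing the components of the $[L_i]$ in $H^2(Z)$, and add the torus $S^1\times c_i$ to $\xi_i$. Now $\xi_i$ restricts to $[L_i]$ on $Y^\circ$. We still have $\xi_i\cdot\xi_j=\xi_i\cdot F=0$ and $w\cdot\xi_i=1$.

\emph{Step 4: the surfaces.}
The line bundle with first Chern class $\xi_i$ has a section over $Y^\circ\times[0,1]$ that vanishes transversely along $L_i\times[0,1]$. Extend it generically to $X$, and let $D_i$ be its zero set. The exterior of $Y^\circ\times[0,1]$ is connected. So by adding tubes there, we can make the exterior part of $D_i$ connected and of genus at least two.

For $i\neq j$, all points of $D_i\cap D_j$ lie in the exterior, and their signed count is zero. We remove them in pairs, by tubing $D_i$ along arcs in the exterior part of $D_j$. Finally, since $F\cdot D_i=0$, tubing along the $D_i$ gives a representative of the class $F$ that is disjoint from them. Thus $z$ is supported away from the $D_i$.
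\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Assume (i), and let $S$ be an embedded sphere. Take $G=SU(n)$ and $g_i=e^{2\pi\sqrt{-1}/n}I$, and take the other $g_j$ to be trivial. The relation in the fundamental group of $S\sm L$ shows that $n$ divides $L_i\cdot S$. Since $n$ is arbitrary, (ii) follows.

Now assume (ii), and suppose first that $G=SU(n)$. Since $\Hom(\pi_1(Y\sm L),SU(n))$ is compact, we may assume that $g_i\in C_{x^i}$ for some weights $x^i$. Take $X$ as in Proposition \ref{prop-embed}, and apply Corollary \ref{cor-flat} to $Y'=\partial(Y^\circ\times[0,1])$. Restricting the resulting representation to the face of $Y'$ on which the link is oriented as $L$ gives the required representation of $\pi_1(Y^\circ\sm L)=\pi_1(Y\sm L)$.

Every compact simple Lie algebra has a subalgebra of the same rank that is a sum of algebras of type $A$ \cite{BS49}. Explicitly, we have $C_l\supset A_1^l$ and $B_l\supset D_l$, and $D_l$ contains a sum of copies of $D_2=A_1^2$ and $D_3=A_3$. The exceptional algebras $G_2,F_4,E_6,E_7,E_8$ contain $A_2,A_2^2,A_2^3,A_7,A_8$ respectively. So for a general $G$ there is a homomorphism $\prod_jSU(n_j)\to G$ whose image contains a maximal torus. We conjugate the $g_i$ into this torus, lift them, and apply the previous case to each factor.
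\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $L$ be the core of the surgery torus in the $0$--surgery, oriented so that its meridian is $\la$. Every embedded sphere separates, so Theorem \ref{thm2} gives the first assertion.

Call $t\in T_n$ \emph{general} if its eigenvalues are distinct and no proper nonempty subset of them has product $1$. General elements form a dense open set. If $\al(\la)$ is general, then $\al$ is irreducible, because $\la$ lies in the commutator subgroup and so has determinant $1$ on every invariant subspace. Also $\al$ is not metabelian, because $\la$ lies in the second commutator subgroup.

The map $\al\mapsto\al(\la)$, from the real algebraic set of representations with $\al(\la)\in T_n$, is onto $T_n$. A surjective semialgebraic map has an analytic section over a dense open set. Choose a ball $B$ of pairwise non-conjugate general elements in this set. This gives the family $\al_t$. The traces of the powers of $\la$ are local coordinates on $B$, so the characters form a smooth family of dimension $n-1$.

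Almost every $t\in B$ generates a dense subgroup of $T_n$. For such a $t$, the closure $H$ of the image of $\al_t$ contains $T_n$. The matrix $\al_t(\mu)$ commutes with $t$, so it lies in $T_n$. Since $\mu$ normally generates the knot group, $H$ is connected. A closed connected subgroup of $SU(n)$ containing $T_n$ is the group of block diagonal matrices for some partition of the coordinates. By irreducibility, $H=SU(n)$. This proves (i).

The characteristic polynomials of the elements of $SU(n)$ are Zariski dense in $\CC^{n-1}$. So some component of $X_n(N_K)$ dominates $\CC^{n-1}$. The determinant argument above shows that its general character is irreducible. This proves (ii).
\end{proof}

\subsection{Examples}\label{sec-examples}
A knot with trivial Alexander polynomial, such as an untwisted Whitehead double, has no irreducible metabelian representations to deform. Theorem \ref{thm1} applies to every nontrivial knot of this kind in $S^3$. It also gives representations of closed manifolds.

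\begin{cor}
Let $K$ and $n$ be as in Theorem \ref{thm1}. There is a constant $c>0$ such that, for all large $|q|$, the fundamental group of $1/q$--surgery on $K$ has at least $c|q|^{n-1}$ conjugacy classes of irreducible $SU(n)$ representations.
\end{cor}

\begin{proof}
Write $t=\exp u$ and $\al_t(\mu)=\exp\varphi(u)$, where $u$ ranges over a small closed ball $B'$ in the Lie algebra of $T_n$ and $\varphi$ is smooth. Then $\al_t$ descends to the surgery exactly when $qu+\varphi(u)$ lies in the lattice $\ker\exp$. Suppose that $v$ is a lattice point such that $v/q$ lies in the concentric ball of half the radius. For large $|q|$, the map $u\mapsto(v-\varphi(u))/q$ is a contraction of $B'$, so it has a fixed point. Distinct lattice points give distinct fixed points.
\end{proof}

A word $\mathsf w$ in the free group of rank $k$ defines a map $G^k\to G$. The commutator map is onto when $G$ is compact, connected and semisimple \cite{Go49}. On the other hand, there are nontrivial words whose image lies in an arbitrarily small neighborhood of the identity \cite{Th13}. Our last example shows that this cannot happen for words that come from simple closed curves.

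\begin{cor}
Suppose that $\mathsf w\neq1$ is represented by a simple closed curve on the boundary of a handlebody of genus $k$. Then $\mathsf w\colon G^k\to G$ is onto for every compact connected semisimple Lie group $G$.
\end{cor}

\begin{proof}
Attach a 2-handle along the curve to obtain a 3-manifold $M$. Let $Y$ be the double of $M$, and let $L$ be the double of the cocore of the handle. The class $[L]\in H^2(Y;\ZZ)$ is pulled back from $M$ by the folding map. The manifold $M$ has the homotopy type of a one-relator complex with nontrivial relator, so the Hurewicz map $\pi_2(M)\to H_2(M)$ is zero \cite{Co54}. Hence $L\cdot S=0$ for every sphere $S$. The handlebody lies in $Y\sm L$, and the curve is a meridian of $L$. The result follows from Theorem \ref{thm2}, since the image of a word map is invariant under conjugation.
\end{proof}

\appendix
\section{Non-vanishing arguments}\label{app}

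In this appendix, we prove Proposition \ref{prop-Lef}. Cutting a Lefschetz fibration into elementary pieces is the strategy of Ozsv\'ath--Szab\'o \cite{OS04} and Kronheimer--Mrowka \cite{KM10}, and it is also used in \cite{DIS24}. In ranks two and three it relies on a computation of eigenvalues in $V$. We replace that computation by a version of Donaldson's positivity argument \cite{Do90}, which was extended to higher rank for ample classes in \cite{DX20}. We need positivity for the class of a fiber, and we obtain it by using twisted bundles.

Fix $g\geq2$. Let $R$ be the double cover of $\PP^1\times\PP^1$ branched along a general curve of bidegree $(2g+2,2)$. One projection makes $R$ a Lefschetz fibration of genus $g$. It has singular fibers, and each of them is irreducible with one node. The other projection makes $R$ a conic bundle, and a component of a singular conic is a section of the first projection.

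Choose a small disk in the base that contains no critical values. Let $C\to\PP^1$ be the double cover branched at six points of this disk, and let $f\colon S\to C$ be the pullback of $R$. Then $C$ has genus two and $f$ has a section. The canonical bundle of $S$ is the pullback of $\mathcal O(g-1,2)$, so $p_g(S)>0$ and $b^+(S)>1$. We write $F_t=f^{-1}(t)$.

\begin{lem}\label{lem-pos}
There are a class $w\in H^2(S;\ZZ)$ with $w\cdot F=1$ and an integer $d$ such that $\Don_{S,w}(\mu_2(F)^d)\neq0$.
\end{lem}

\begin{proof}
Since $p_g>0$, the quotient of $H^2(S;\ZZ)$ by the N\'eron--Severi group is free and nonzero. A primitive element of it determines a Brauer class of order $n$. By de Jong's theorem \cite{dJ04}, there is a twisted vector bundle $E_0$ of rank $n$ for this class. Its characteristic class in $H^2(S;\ZZ/n)$ has an integral lift $w$. After an elementary transformation along the section, we may take $w\cdot F=1$.

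Every twisted sheaf for this Brauer class has rank divisible by $n$. So a torsion-free twisted sheaf of rank $n$ has no subsheaf of intermediate rank, and it is stable for every polarization. For the same reason, its Harder--Narasimhan filtration on the generic fiber is trivial. As its degree there is $1$, it is stable on all but finitely many fibers.

Let $\mathfrak M_\De$ be the moduli space of these sheaves with the same determinant as $E_0$ and with discriminant $\De\in\De(E_0)+2n\ZZ$. Let $M_\De$ be the locally free locus. These spaces are of finite type, and they are empty for $\De<0$. By the Kobayashi--Hitchin correspondence \cite{RS88,Wa12}, $M_\De$ is the instanton moduli space of $(S,w)$ for a K\"ahler metric, and it contains no reducibles. Its expected complex dimension is $d(\De)=\De-(n^2-1)\chi(\mathcal O_S)$.

We use the following theorem of Lieblich \cite{Li07}, which extends results of O'Grady: if the order of the Brauer class equals the rank, then $\mathfrak M_\De$ is irreducible for all large $\De$.

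\begin{claim}
For large $\De$, the space $\mathfrak M_\De$ has dimension $d(\De)$. It has a dense open subset $U$ of unobstructed bundles that are stable on every smooth fiber and simple on every singular fiber.
\end{claim}

Choose a line bundle $P$ into which $K_S(F_t)$ embeds for every $t$. A nonzero traceless map $E\to E\otimes P$ is not scalar at a general point. So it does not preserve the kernel of a general surjection from $E$ onto a skyscraper sheaf. Passing to this kernel raises $\De$ by $2n$ and lowers $\dim\Hom(E,E\otimes P)_0$. Hence there is a $\De_0$ such that, for $\De\geq\De_0$, the space $\mathfrak M_\De$ is irreducible and its general point has $\Hom(E,E\otimes P)_0=0$. Such a point is unobstructed, so the dimension is $d(\De)$. Let $c_0$ be an upper bound for $\dim M_\De$ over all $\De<\De_0$.

The sheaves of colength $l\geq1$ in their double duals form a family of dimension at most $\dim M_{\De-2nl}+(n+1)l$, by \cite[Theorem 6.A.1]{HL10}. This is at most $d(\De)-(n-1)l$ or $c_0+(n+1)\De/2n$, and both are less than $d(\De)$ for large $\De$. So the general point $E$ is locally free.

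For this $E$, Serre duality gives $H^2(\End_0E(-F_t))=0$ for all $t$. Hence restriction to $F_t$ is a smooth map near $E$, to the stack of bundles on $F_t$ with fixed determinant. On a smooth fiber, the unstable bundles have codimension at least $(n-1)(g-1)+1\geq2$. As $t$ varies in a curve, the general $E$ is therefore stable on all smooth fibers. On each of the finitely many singular fibers, the general bundle has stable pullback to the normalization, which has genus $g-1\geq1$. Such a bundle is simple. This proves the claim.

For $E\in U$, the sheaf $f_*\End_0E$ vanishes and $R^1f_*\End_0E$ is locally free. So the tangent space $H^1(\End_0E)$ equals $H^0(C,R^1f_*\End_0E)$, and a nonzero tangent vector has nonzero restriction to a general fiber. Thus restriction to a general fiber is nonconstant on any given subvariety of $U$ of positive dimension.

Fix a large $\De$ and put $d=d(\De)$. We choose distinct smooth fibers $F_1,\dots,F_d$ and divisors $H_i\subset M(F_i)$ in turn, and we write $Z_i=Z(F_i,H_i)$. At the $i$-th step, consider the intersections of $M_\De\sm U$, and of each $M_{\De'}$ with $\De'<\De$, with any subcollection of $Z_1,\dots,Z_{i-1}$. These have finitely many irreducible components in all. Pick a point in each component. All the chosen points are stable on a general fiber $F_i$, and a general $H_i$ avoids their restrictions. So $Z_i$ lowers the dimension of each of these components.

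By the previous paragraph and Bertini's theorem, a general choice also keeps $U\cap Z_1\cap\dots\cap Z_i$ nonempty and transverse. At the end, $M_\De\cap Z_1\cap\dots\cap Z_d$ is a nonempty finite transverse intersection contained in $U$.

An ideal connection with $l\geq1$ bubbles lies over $M_{\De-2nl}$, and it releases at most $l$ constraints. The dimension of $M_{\De-2nl}$ is at most $d-2nl$ or $c_0$. Since $l\leq\De/2n$, both numbers are less than $d-l$ for large $\De$. So the remaining constraints cannot all be satisfied, and Lemma \ref{lem-count} finishes the proof.
\end{proof}

Let $J$ be the Lefschetz fibration of genus $g$ over a disk with one non-separating vanishing cycle. It is unique up to diffeomorphism, and a class in $H^2(J;\ZZ)$ is determined by its degree on $F$. We give $J$ the class of degree one.

\begin{lem}\label{lem-idem}
There is an idempotent $e\in V$, which is a polynomial in the $a_r$, the $b_r$ and $\ep$, such that $\dim eV=1$ and $e$ does not annihilate the relative invariant of $J$.
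\end{lem}

\begin{proof}
The algebra $V$ is a product of local algebras. Its odd generators are nilpotent, so the idempotents of the factors are polynomials in the even generators. Let $\mathfrak n$ be the nilradical of $V$.

Decompose $C$ into a disk $\Omega_0$ containing all the critical values, two one-holed tori $\Omega_1$ and $\Omega_2$, and a pair of pants. By the construction of $C$, we can do this so that $f$ is trivial over the complement of $\Omega_0$. For each curve $c\subset F$, the tori $\partial\Omega_i\times c$ bound in $S$. So $w$ restricts to the class $S^1\times{\rm pt}$ over each $\partial\Omega_i$. Let $\phi_i\in V$ be the relative invariant of $f^{-1}(\Omega_i)$. Lemma \ref{lem-pos} and gluing give $\phi_0\phi_1\phi_2\neq0$.

Let $i$ be $1$ or $2$. Capping off $\Omega_i\times F$ gives $S^1\times(S^1\times F)$. By (\ref{eq-trace}), for $v\in V$ we have
$$\langle\phi_i,v\rangle\doteq\str\big(\ep(\sigma)v\mid I(S^1\times F,\ga)\big)$$
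for some $\sigma$ and some $\ga$ with $\ga\cdot F=1$. The right side vanishes if $v$ is nilpotent. Since the pairing is invariant and nondegenerate, $\mathfrak n\phi_i=0$.

Choose the idempotent $e$ of a local factor with $e\phi_0\phi_1\phi_2\neq0$. Since $\mathfrak n\phi_1=0$, the element $e\phi_2$ is not in $\mathfrak n$. So it is a unit of $eV$. It is annihilated by $\mathfrak n$, and hence $eV=\CC e$. Finally, $\phi_0$ is the image of the relative invariant of $J$ under a cobordism map. This map commutes with $e$, because all the fibers are homologous. Since $e\phi_0\neq0$, the last assertion follows.
\end{proof}

The next lemma is the excision argument of \cite{KM10}.

\begin{lem}\label{lem-exc}
Let $W$ be an $F$--bundle over a pair of pants, regarded as a cobordism from $Y_1\sqcup Y_2$ to $Y_3$, with any relative cycle $w$ such that $w\cdot F=1$. Then $W$ induces an isomorphism
$$eI(Y_1)\otimes eI(Y_2)\to eI(Y_3).$$
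For every $F$--bundle $Y$ over a circle and every $\ga$ with $\ga\cdot F=1$, the space $eI(Y,\ga)$ is one-dimensional.
\end{lem}

\begin{proof}
The pairing is nondegenerate on the line $eV$, so the identity of $eV$ is a nonzero multiple of $v\mapsto\langle v,1\rangle e$. Consider an $F$--bundle over a surface, and a circle in the base over which the bundle and the cycle are $(S^1\times F,S^1\times{\rm pt})$. By gluing, cutting along this circle and capping with two copies of $D^2\times F$ changes the induced map on $e$--parts by a nonzero factor.

Let $\overline W$ be the mirror image of $W$, with the mirrored cycle. In the base of $\overline W\circ W$, take the double of an arc that separates the two incoming boundary circles. In the base of $W\circ\overline W$, take the double of an arc that joins them. Over a doubled arc the bundle is trivial and the cycle is homologous to $S^1\times{\rm pt}$.

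Cutting and capping along these circles gives $[0,1]\times(Y_1\sqcup Y_2)$ and $[0,1]\times Y_3$ respectively, with some relative cycles. These cobordisms induce isomorphisms. So both composites are isomorphisms on $e$--parts, which proves the first assertion.

Now apply this to the complement of a neighborhood of a fiber in $[0,1]\times Y$. We get $eI(Y,\ga)\otimes eI(-Y,-\ga)\cong eV$, which proves the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-Lef}]
Cut the base sphere into disks that each contain one critical value, pairs of pants, and one disk with no critical value. Insert $e$ along a fiber. By Lemma \ref{lem-exc}, the $e$--part of the instanton homology of each boundary is a line, and each pair of pants induces an isomorphism.

Each singular disk is a copy of $J$. Its cycle differs from the one in Lemma \ref{lem-idem} only by a cycle in a collar of the boundary, which induces an isomorphism commuting with $e$. So it contributes a nonzero vector. The last disk contributes the functional $\langle\,\cdot\,,\ep^i\rangle$ for some $i$, which is nonzero on $eV$. Hence the composite is nonzero.

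Write $e=\sum_j\ep^jz_j$, where the $z_j$ are polynomials in the $a_r$ and $b_r$. By gluing, the composite is a linear combination of the numbers $\Don_{X,w+jF}(z_j)$. So one of them is nonzero.
\end{proof}

\end{document}
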